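\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sym}{\mathcal{S}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ep}{\epsilon}
\newcommand{\eperp}{\langle e\rangle^{\perp}}
\newcommand{\Fb}{\overline{F}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Fully Nonlinear Level Set PDE in All Dimensions]{Homogenization of Fully Nonlinear Level Set PDE in All Dimensions, with Algebraic Rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

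\begin{abstract}
We study second order level set PDE with oscillating coefficients in the parabolic scaling. Morfe proved periodic homogenization in dimension two and, for quasi-linear operators with $C^{2,\alpha}$ coefficients, in higher dimensions. We prove it for fully nonlinear operators in every dimension, with no convexity assumption, in periodic and almost periodic media. For Lipschitz periodic operators and arbitrary Lipschitz initial data we obtain an algebraic rate of convergence, even though the effective operator may jump at every rational direction. We also show that the jumps decay like a power of the height of the direction. Finally, we prove homogenization with an algebraic rate in random media with a finite range of dependence.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the limit $\ep\to0^+$ in the level set equation
\begin{equation}\label{E:eps}
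\left\{\begin{array}{rl}
u^\ep_t-F(Du^\ep,D^2u^\ep,\ep^{-1}x)=0 & \text{in } \R^d\times(0,\infty),\\
u^\ep=u_0 & \text{on } \R^d\times\{0\}.
\end{array}\right.
\end{equation}
The geometric operator $F$ is uniformly elliptic along level sets and leaves hyperplanes at rest. We ask whether, and how fast, $u^\ep$ converges to the solution of an effective equation
\begin{equation}\label{E:eff}
\left\{\begin{array}{rl}
\bar u_t-\Fb(D\bar u,D^2\bar u)=0 & \text{in } \R^d\times(0,\infty),\\
\bar u=u_0 & \text{on } \R^d\times\{0\}.
\end{array}\right.
\end{equation}

Morfe \cite{M} proved convergence in periodic media in two cases: when $d=2$, and when $F$ is quasi-linear with $C^{2,\alpha}$ coefficients. He also found that, for $d\ge3$, the effective operator of a generic quasi-linear problem is discontinuous at every rational direction. He left the fully nonlinear case open for $d\geq 3$, the obstruction being that correctors need not be $C^2$. No rate of convergence for \eqref{E:eps} is given in \cite{M}.

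We prove that fully nonlinear equations homogenize in all dimensions, and that periodicity can be relaxed to almost periodicity. If $F$ is periodic and Lipschitz, we further prove that
\[
|u^\ep(x,t)-\bar u(x,t)|\le C\Lip(u_0)\,\ep^{\beta}\,t^{\frac{1-\beta}{2}}
\]
for some $\beta>0$ depending only on dimension and ellipticity. This estimate needs no Diophantine condition on the normals and no smoothness of $\bar u$, so it remains valid through singularities and fattening. The method also applies to random media with a finite range of dependence.

\subsection{Literature review}
The viscosity theory of second order level set equations is due to Evans and Spruck \cite{ES} and Chen, Giga, and Goto \cite{CGG}. Their homogenization has mostly been studied in the hyperbolic scaling, which leads to a first order limit. See Lions and Souganidis \cite{LS} and Caffarelli and Monneau \cite{CM} and, for random media, Armstrong and Cardaliaguet \cite{AC} and the recent quantitative work of Fischer and Ingmanns \cite{FI}. In the parabolic scaling, forced motions of graphs and planes were considered in \cite{BCN,CNV}, and the Allen--Cahn equation with periodic mobility in \cite{M2}. The closest work to ours is \cite{M}. We know of no earlier result on \eqref{E:eps} that treats fully nonlinear operators with $d\ge3$, gives a rate for general data, or treats random media.

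Several ideas below come from earlier papers. The reduction of the cell problem to hyperplanes is from \cite{M}. So is the two-scale picture near a rational direction, which is adapted there from Feldman and Kim \cite{FK}. Flattening the penalization near bad directions goes back to Gurtin, Soner, and Souganidis \cite{GSS}, Ohnuma and Sato \cite{OS}, and Ishii \cite{I}, and was developed further in \cite{M,MS}. The use of contact sets of positive density is due to Caffarelli, Souganidis, and Wang \cite{CSW}. Caffarelli and Souganidis \cite{CS1,CS2} introduced the technique of deriving rates from test functions that touch on balls of definite size, and Lemma \ref{L:sums} is built on it. Our only probabilistic input is the error estimate of Armstrong and Smart \cite{AS}.

\subsection{Organization of the Paper}
Section \ref{S:main} states the results and Section \ref{S:ex} gives examples. The effective operator is constructed in Section \ref{S:cell}, and its directional limits are found in Section \ref{S:disc}. Section \ref{S:comp} proves a quantitative comparison principle and deduces homogenization. Section \ref{S:test} develops a perturbed test function method for nonsmooth correctors, which is applied to periodic media in Section \ref{S:per} and to random media in Section \ref{S:ran}. The appendices contain standard estimates and the construction of the penalization.

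\subsection{Notation}
Throughout, $d\ge2$ and $n=d-1$. We write $|\cdot|$ for the Euclidean norm, $\hat p=p/|p|$, and $\|\cdot\|$ for the operator norm on the space $\Sym_d$ of symmetric matrices. For $e\in S^{d-1}$, $\eperp$ is the hyperplane normal to $e$ and $\tilde X_e=(\Id-e\otimes e)X(\Id-e\otimes e)$. The Hessian of a function on $\eperp$ is regarded as an element of $\Sym_d$ that annihilates $e$. Balls $B_r(z)$ and $B_r=B_r(0)$ are taken in the space under discussion. The Pucci operators $\mathcal P^+(Y)$ and $\mathcal P^-(Y)$ are the maximum and minimum of $\tr(aY)$ over $\lambda\Id\le a\le\Lambda\Id$. All differential inequalities are meant in the viscosity sense.

Constants $C$ depend on $d,\lambda,\Lambda$ and, when it is present, on the Lipschitz constant $L$. Exponents never depend on $L$.

\section{Main Results}\label{S:main}

\subsection{Homogenization for $d\ge2$}
Let $\Omega$ be a compact metrizable abelian group with Haar probability measure $d\omega$, and let $\iota:\R^d\to\Omega$ be a continuous homomorphism with dense range. We omit $\iota$ from the notation. This is the usual model of an almost periodic medium, and $\Omega=\T^d$ is the periodic case.

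Let $H_e$ be the closure of the image of $\eperp$ in $\Omega$. Call $e$, and its positive multiples, \emph{irrational} if $H_e=\Omega$ and \emph{rational} otherwise. A rational direction is parallel to the frequency of a nontrivial character of $\Omega$, so there are only countably many. For $\T^d$ they are the vectors $\hat k$ with $k\in\Z^d\setminus\{0\}$.

We assume that $F:(\R^d\setminus\{0\})\times\Sym_d\times\Omega\to\R$ has the following properties, where $e$ ranges over $S^{d-1}$ and $0<\lambda<\Lambda$.
\begin{itemize}
\item[(i)] (Geometric) $F(\nu p,\nu X+\mu p\otimes p,\omega)=\nu F(p,X,\omega)$ for $\nu>0$, $\mu\in\R$.
\item[(ii)] (Stationary planes) $F(e,0,\omega)=0$.
\item[(iii)] (Ellipticity) $\lambda\tr\tilde Y_e\le F(e,X+Y,\omega)-F(e,X,\omega)\le\Lambda\tr\tilde Y_e$ for $Y\ge0$.
\item[(iv)] (Regularity) $F$ is continuous.
\item[(v)] (Comparison on hyperplanes) Let $w_1$ and $-w_2$ be bounded and upper semi-continuous in a ball of $\eperp$. If
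\[
F(e,D^2w_1,\omega+z)\ge c_1,\qquad F(e,D^2w_2,\omega+z)\le c_2
\]
there, with constants $c_1>c_2$, then $w_1-w_2$ has no local maximum.
\end{itemize}
If $\tilde X_e=\tilde X'_e$, then $X\le X'+s\Id+C_s\,e\otimes e$ for every $s>0$. By (iii), $F(e,X,\omega)$ therefore depends on $X$ only through $\tilde X_e$. With $C_0=n\Lambda$, it is $C_0$-Lipschitz in $X$, and
\begin{equation}\label{E:bound}
|F(p,X,\omega)|\le C_0\|\tilde X_{\hat p}\|.
\end{equation}

A \emph{solution} of \eqref{E:eps} or \eqref{E:eff} is a locally bounded function whose upper and lower semi-continuous envelopes are a subsolution and a supersolution, and both equal $u_0$ at $t=0$. As usual, the operator is replaced by its upper, respectively lower, semi-continuous envelope, formed from the dense set on which it is defined. Solutions exist by Perron's method (Appendix \ref{A:tech}).

\begin{theorem}\label{T:hom}
Let $d\ge2$ and let $F$ satisfy (i)--(v). There is an operator $\Fb(p,X)$, defined for irrational $p$ and satisfying (i)--(iii), such that for each $u_0\in UC(\R^d)$:
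\begin{itemize}
\item[(a)] problem \eqref{E:eff} has a unique solution $\bar u$, and $\bar u$ is continuous;
\item[(b)] any solutions $u^\ep$ of \eqref{E:eps} converge to $\bar u$ locally uniformly in $\R^d\times[0,\infty)$.
\end{itemize}
\end{theorem}

\begin{remark}
Assumptions (i)--(iv) are those of \cite{M}, up to the values of $\lambda$ and $\Lambda$. The fifth assumption there is different: it ensures uniqueness for \eqref{E:eps}, which we do not need. Our (v) holds automatically if $d=2$, if $F$ is quasi-linear, or if $F$ is Lipschitz in space (Proposition \ref{P:ex}). Thus Theorem \ref{T:hom} contains the convergence statements of \cite[Theorems 1 and 2]{M}.
\end{remark}

\subsection{Rate of Convergence in Periodic Media}
The quantitative results use one more assumption:
\begin{itemize}
\item[(vi)] (Lipschitz) For $e,e'\in S^{d-1}$ and $y,y'\in\R^d$,
\[
|F(e,X,y)-F(e',X,y')|\le L\|X\|\,(|e-e'|+|y-y'|).
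\]
\end{itemize}

\begin{theorem}\label{T:rate}
Let $d\ge 2$ and $\Omega=\T^d$, and let $F$ satisfy (i)--(iii) and (vi). There are $\beta=\beta(d,\lambda,\Lambda)\in(0,1)$ and $C=C(d,\lambda,\Lambda,L)$ such that, for every Lipschitz $u_0$ and all $\ep>0$, $t\geq0$,
\[
\sup_{x\in\R^d}|u^\ep(x,t)-\bar u(x,t)|\le C\Lip(u_0)\,\ep^\beta\,t^{\frac{1-\beta}2}.
\]
\end{theorem}

The exponent produced by the proof is small, and we make no claim about the optimal one.

\subsection{(Dis)continuity of the Homogenized Operator}
In Section \ref{S:cell} we associate with every $e$ a continuous function $F_e^\perp(X,\omega)$, the homogenized operator of the hyperplane through $\omega$ with normal $e$. It satisfies (ii) and (iii), it is constant on cosets of $H_e$, and it equals $\Fb(e,X)$ when $e$ is irrational.

Given $X$, a unit vector $\eta\in\eperp$, and $c\in\R$, define $g_c\in C(\Omega)$ by
\begin{equation}\label{E:gc}
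F_e^\perp\big(X+g_c(\omega)\,\eta\otimes\eta,\ \omega\big)=c.
\end{equation}
By (iii), exactly one $c$ satisfies $\int_\Omega g_c\,d\omega=0$. We call it $\Fb^\eta(e,X)$.

\begin{theorem}\label{T:disc}
(a) Assume (i)--(v). If unit vectors $e_j\ne e$ satisfy $e_j\to e$ and $(e-e_j)/|e-e_j|\to\eta$, then $F^\perp_{e_j}(X,\cdot)\to\Fb^\eta(e,X)$ uniformly in $\Omega$. In particular, $\Fb$ extends continuously to $p\neq0$ when $d=2$.

(b) Under the assumptions of Theorem \ref{T:rate}, there is an $\alpha=\alpha(d,\lambda,\Lambda)>0$ such that, if $k\in\Z^d$ is primitive and $e=\hat k$, then
\[
\Fb^*(e,X)-\Fb_*(e,X)\le\osc_{\T^d}F_e^\perp(X,\cdot)\le C\|X\|\,|k|^{-\alpha/3}.
\]
\end{theorem}

Part (a) is a nonlinear version of \cite[Theorem 4]{M}. Part (b) gives the estimate asked for in \cite[Section 7.1]{M}, with a H\"older modulus.

\subsection{Random Media}
Now let $F(p,X,y)$, $y\in\R^d$, be a random operator satisfying (i)--(iii) and (vi) with deterministic constants. Assume that its law is invariant under all translations in $y$, and that its restrictions to two sets of $y$'s at distance at least $1$ are independent.

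\begin{theorem}\label{T:random}
There is a deterministic operator $\Fb$, continuous for $p\ne0$ and satisfying (i)--(iii), such that, almost surely, the conclusions of Theorem \ref{T:hom} hold for all $u_0\in UC(\R^d)$. Moreover, there are $\beta(d,\lambda,\Lambda)>0$ and $C(d,\lambda,\Lambda,L)$ such that, for $\ep\in(0,1]$, on an event of probability at least $1-C\exp(-\ep^{-\beta})$,
\[
\sup_{B_1\times[0,1]}|u^\ep-\bar u|\le C\Lip(u_0)\,\ep^\beta\quad\text{for every Lipschitz }u_0.
\]
\end{theorem}

\subsection{Strategy of Proof}
Blowing up $u^\ep$ at a contact point gives a subsolution of the cell problem that attains its maximum. We define the effective operator through such one-sided objects. The qualitative theory then needs no correctors at all.

For the rates we double variables, with a penalization that keeps the normal at the maximum point away from a prescribed finite set of directions. A quantitative substitute for the theorem on sums then produces a paraboloid that touches one of the two solutions on a ball of polynomial size.

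This paraboloid is perturbed by a corrector. In the periodic case we use the exact corrector of a best rational approximation $\hat k$ of the normal. The hyperplanes normal to $k$ through lattice points are $|k|^{-1}$ apart. On unit balls, the corrector turns out to be Lipschitz modulo linear functions, with constant $C|k|^{1-\alpha/2}$. The product of these two numbers is a negative power of $|k|$, and it controls the error.

\section{Examples}\label{S:ex}

\begin{prop}\label{P:ex}
Let $F$ satisfy (i)--(iv). Then (v) holds in each of the following cases:
\begin{itemize}
\item[(a)] $d=2$;
\item[(b)] $F$ is linear in $X$;
\item[(c)] $|F(e,X,\omega+y)-F(e,X,\omega)|\le L\|X\||y|$ for all $y\in\R^d$.
\end{itemize}
\end{prop}

\begin{proof}
In case (a), the inequalities in (v) read $w_1''\ge g_1$ and $w_2''\le g_2$ with continuous $g_1>g_2$. Hence $w_1-w_2$ is strictly convex.

In the other cases, suppose that there is a local maximum at $z_0$. Subtracting a small multiple of $|z-z_0|^2$ from $w_1$ and decreasing $c_1$ slightly, we may assume that it is strict. In case (c), doubling variables and using \eqref{E:matrix} below gives
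\[
c_1-c_2\le L\|Y\||z-z'|-\lambda\tr(Y'-Y)\le C\mu|z-z'|^2.
\]
The right side tends to $0$ as $\mu\to\infty$, a contradiction.

In case (b), write the operator as $\tr(a(z)Y)$. After adding a constant to $w_1$, we have $w_1(z_0)>w_2(z_0)$, while $w_1<g<w_2$ on the boundary of a small ball $B\ni z_0$ for some smooth $g$. Let $v\in W^{2,2n}(B)$ solve $\tr(aD^2v)=c_1$ with boundary values $g$ \cite[Theorem 9.15]{GT}. Take smooth $v_j\to v$ in $W^{2,2n}$ and smooth $f_j>|\tr(aD^2v_j)-c_1|$ with $f_j\to0$ in $L^{2n}$. The solution of $\mathcal P^+(D^2\zeta_j)=-f_j$ with zero boundary values is $C^2$ in $B$ by the Evans--Krylov theory, and $\zeta_j\to0$ uniformly by the ABP estimate \cite{CC}. The functions $v_j+\zeta_j$ and $v_j-\zeta_j$ are strict classical super- and subsolutions of $\tr(aD^2w)=c_1$. Comparing with them gives $w_1\le v\le w_2$, which fails at $z_0$.
\end{proof}

Consequently, Theorem \ref{T:hom} applies to the quasi-linear operators $m(y,\hat p)^{-1}\tr(a(y,\hat p)\tilde X_{\hat p})$ as soon as $m>0$ and $a>0$ are continuous. It also applies to the Isaacs operators
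\[
F(p,X,y)=\sup_i\inf_j\tr\big(a^{ij}(y,\hat p)\tilde X_{\hat p}\big),\qquad\lambda\Id\le a^{ij}\le\Lambda\Id,
\]
if the $a^{ij}$ are equicontinuous and uniformly Lipschitz in $y$. If they are uniformly Lipschitz in both variables, then (vi) holds. In particular, Theorem \ref{T:rate} covers the operators of \cite[Corollary 1]{M}, for which $\Fb$ is discontinuous at every rational direction.

\section{The Cell Problem}\label{S:cell}

In this section and the next we assume (i)--(v). The cell problem is
\begin{equation}\label{E:cell}
F(e,X+D^2w,\omega+z)=c,\qquad z\in\eperp.
\end{equation}
Subsolutions satisfy it with $\ge$, and supersolutions with $\le$.

\subsection{One-sided Solutions}

\begin{definition}
We write $\omega\in\mathcal A^+(e,X,c)$ if \eqref{E:cell} has an upper semi-continuous subsolution $w:\eperp\to[-\infty,0]$ with $w(0)=0$. We write $\omega\in\mathcal A^-(e,X,c)$ if it has a lower semi-continuous supersolution $w:\eperp\to[0,\infty]$ with $w(0)=0$. The inequalities are tested only where $w$ is finite.
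\end{definition}

Equation \eqref{E:cell} also makes sense for $z\in\R^d$. It involves only tangential derivatives, so a subsolution on $\eperp$, extended by $-\infty$, is a subsolution in $\R^d$.

\begin{lemma}\label{L:blow}
Let $w_j\le0=w_j(0)$ be upper semi-continuous on balls that exhaust $\R^d$. Suppose that they are subsolutions of equations whose operators converge locally uniformly to that of \eqref{E:cell}. Then $\omega\in\mathcal A^+(e,X,c)$. The same holds if the $w_j$ depend on an extra variable $\tau\in\R$ that does not enter the limit equation. In particular, the relations $\omega\in\mathcal A^\pm(e,X,c)$ are closed in $(e,X,c,\omega)$.
\end{lemma}

\begin{proof}
The half-relaxed limit $w=\limsup^*w_j$ is a subsolution with $w\le0=w(0)$. So is $w-i(\langle z,e\rangle^2+\tau^2)$ for every $i$, and hence so is the decreasing limit of these functions as $i\to\infty$. That limit equals $w$ on $\{\langle z,e\rangle=\tau=0\}$ and $-\infty$ elsewhere. The statement about $\mathcal A^-$ is symmetric.
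\end{proof}

If $\omega\in\mathcal A^+(e,X,c)$, testing with the zero function gives $c\le C_0\|X\|$. Also, $w=0$ is a subsolution when $c=-C_0\|X\|$. By Lemma \ref{L:blow}, for each coset $\mathcal C=\omega+H_e$ we may therefore define
\[
c^+=\max\{c:\mathcal A^+(e,X,c)\cap\mathcal C\ne\emptyset\},\qquad
c^-=\min\{c:\mathcal A^-(e,X,c)\cap\mathcal C\ne\emptyset\}.
\]

\begin{prop}\label{P:ergodic}
We have $c^+=c^-$. The common value $F_e^\perp(X,\omega)$ is continuous in $(X,\omega)$ and satisfies (ii) and (iii).
\end{prop}

\begin{proof}
\textbf{Step 1: $c^+\le c^-$.} Fix $\gamma>0$. Let $w$ be a subsolution witnessing $\omega_0\in\mathcal A^+(e,X,c^+)\cap\mathcal C$. Then $w_\gamma=w-\gamma|z|^2$ is a subsolution with constant $c^+-2C_0\gamma$, and $\mathcal P^+(D^2w_\gamma)\ge-K$ for $K=2C_0(\|X\|+\gamma)$.

For $|\xi|\le R$, the maximum points of $w_\gamma+\langle\xi,\cdot\rangle$ lie in $\overline B_{R/\gamma}$. By Lemma \ref{L:ABP}, together they fill a set of measure at least $C^{-1}(R/K)^n$. If $z$ is one of them, recentering at $z$ shows that $\omega_0+z$ lies in the closed set
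\[
\mathcal K^+=\mathcal A^+(e,X,c^+-2C_0\gamma)\cap\mathcal C.
\]
As $R\to\infty$, the points $\omega_0+z$ with $z\in B_{R/\gamma}$ equidistribute in $\mathcal C$, as one checks on characters of $H_e$. Since $\mathcal K^+$ is closed, it has positive Haar measure in $\mathcal C$. The same holds for $\mathcal K^-=\mathcal A^-(e,X,c^-+2C_0\gamma)\cap\mathcal C$.

The measure of $(\mathcal K^++h)\cap\mathcal K^-$ is a continuous function of $h\in H_e$ with positive integral. Hence there are $\omega_1\in\mathcal K^+$ and $z_0\in\eperp$ with $\omega_1+z_0\in\mathcal K^-$. On the hyperplane through $\omega_1$ we thus have a subsolution $w_1\le0$ with constant $c^+-2C_0\gamma$ and a supersolution $w_2\ge0$ with constant $c^-+2C_0\gamma$.

Both are finite almost everywhere by Lemma \ref{L:ABP}. So $w_1-\gamma|z|^2-w_2$ attains a finite maximum. Near the maximum point we may make both functions bounded without affecting the maximum: take the maximum of $w_1$ with a very negative quadratic subsolution, and treat $w_2$ symmetrically. Now (v) gives $c^+-4C_0\gamma\le c^-+2C_0\gamma$. Let $\gamma\to0$.

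\textbf{Step 2: $c^+\ge c^-$.} Suppose that $c^+<c<c^-$. For a large $K$ and every $R$, Perron's method gives $v_R$ on $\overline B_R$ such that $|v_R|\le K(R^2-|z|^2)$, $v_R^*$ is a subsolution of \eqref{E:cell}, and $(v_R)_*$ is a supersolution. By symmetry, assume that $v_R^*(0)\ge0$ along a sequence $R\to\infty$. A maximum point $z_R$ of $v_R^*-\gamma|z|^2$ satisfies $\gamma|z_R|^2\le K(R^2-|z_R|^2)$, so its distance to $\partial B_R$ tends to infinity. Recenter at $z_R$ and apply Lemma \ref{L:blow} along a subsequence for which $\omega+z_R$ converges. This gives $c^+\ge c-2C_0\gamma$, which is false for small $\gamma$.

\textbf{Step 3: Properties.} By Lemma \ref{L:blow} and the compactness of $H_e$, $c^+$ is upper and $c^-$ is lower semi-continuous in $(X,\omega)$. The bound $|c^+|\le C_0\|X\|$ gives (ii). For $Y\ge0$, a subsolution for $(X,c)$ is one for $(X+Y,c+\lambda\tr\tilde Y_e)$, and a subsolution for $(X+Y,c)$ is one for $(X,c-\Lambda\tr\tilde Y_e)$. This gives (iii).
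\end{proof}

\subsection{The Homogenized Operator}
Define
\[
F^+(e,X)=\max_{\Omega}F_e^\perp(X,\cdot),\qquad F^-(e,X)=\min_\Omega F_e^\perp(X,\cdot),
\]
and $F^\pm(p,X)=|p|F^\pm(\hat p,X/|p|)$ for $p\ne0$. These operators satisfy (i)--(iii). Since $F^+(e,X)$ is the largest $c$ with $\mathcal A^+(e,X,c)\ne\emptyset$, Lemma \ref{L:blow} shows that $F^+$ is upper semi-continuous in $(p,X)$. Likewise, $F^-$ is lower semi-continuous. They agree when $p$ is irrational, and we define $\Fb(p,X)$ to be the common value. It follows that
\begin{equation}\label{E:sandwich}
F^-\le\Fb_*\le\Fb^*\le F^+\qquad\text{for }p\ne0.
\end{equation}

\begin{prop}\label{P:relaxed}
Let $u^+=\limsup^*u^\ep$ and $u^-=\liminf_*u^\ep$. At contact points with nonzero gradient, $u^+_t\le F^+(Du^+,D^2u^+)$ and $u^-_t\ge F^-(Du^-,D^2u^-)$.
\end{prop}

\begin{proof}
The limits are finite by Lemma \ref{L:barrier}. Let $u^+-\varphi$ have a strict local maximum at $(x_0,t_0)$, where $t_0>0$ and $D\varphi(x_0,t_0)\ne0$. Multiplying all functions by a constant, assume that $e=D\varphi(x_0,t_0)$ is a unit vector. There are $\ep_j\to0$ and points $(x_j,t_j)\to(x_0,t_0)$ that maximize $f_j=(u^{\ep_j})^*-\varphi$ over a fixed neighborhood. We may assume that $\ep_j^{-1}x_j\to\omega$ in $\Omega$. The functions
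\[
w_j(z,\tau)=\ep_j^{-2}\big[f_j(x_j+\ep_jz,t_j+\ep_j\tau)-f_j(x_j,t_j)\big]\le0
\]
vanish at the origin and satisfy
\[
\varphi_t+\ep_j\partial_\tau w_j\le F\big(D\varphi+\ep_jDw_j,\ D^2\varphi+D^2w_j,\ \ep_j^{-1}x_j+z\big).
\]
By Lemma \ref{L:blow}, $\omega\in\mathcal A^+(e,D^2\varphi(x_0,t_0),\varphi_t(x_0,t_0))$, which gives the claim. The proof for $u^-$ is symmetric.
\end{proof}

\section{Directional Limits of the Homogenized Operator}\label{S:disc}

\begin{proof}[Proof of Theorem \ref{T:disc}(a)]
By symmetry it suffices to show that $\limsup F^+(e_j,X)\le\Fb^\eta(e,X)$. Suppose instead that, along a subsequence,
\[
c_j:=F^+(e_j,X)\to c>c'>\Fb^\eta(e,X).
\]
Let $w_j$ witness $\omega_j\in\mathcal A^+(e_j,X,c_j)$, and assume that $\omega_j\to\omega$.

The function $g=g_{c'}$ of \eqref{E:gc} is continuous and $H_e$-invariant, and it has positive mean. The line $\R e$ is dense in $\Omega/H_e$, so the almost periodic function $s\mapsto g(\omega+se)$ has the same mean. Hence the solution of
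\[
f''(s)=g(\omega+se),\qquad f(0)=f'(0)=0,
\]
tends to $+\infty$ as $|s|\to\infty$. In particular, $f\ge-K$ for some $K\geq 0$.

Put $\theta_j=|e-e_j|$ and $\eta_j=(e-e_j)/\theta_j$. For $z\in\langle e_j\rangle^\perp$ we have $\langle z,e\rangle=\theta_j\langle z,\eta_j\rangle$. Fix $\gamma>0$, and let $z_j\in\langle e_j\rangle^\perp$ maximize
\[
W_j(z)=w_j(z)-\theta_j^{-2}f(\theta_j\langle z,\eta_j\rangle)-\gamma|z|^2.
\]
Since $W_j(0)=0$, we have $\gamma\theta_j^2|z_j|^2\le K$. So $s_j=\langle z_j,e\rangle$ is bounded. Along a subsequence, $s_j\to s$ and $\omega_j+z_j\to\omega'$. Necessarily $\omega'\in\omega+se+H_e$, and so $f''(s)=g(\omega')$.

The function $W=W_j(z_j+\cdot)-W_j(z_j)\le0$ satisfies
\[
F\big(e_j,\ X+f''(s_j+\theta_j\langle z,\eta_j\rangle)\,\eta_j\otimes\eta_j+2\gamma\Id+D^2W,\ \omega_j+z_j+z\big)\ge c_j.
\]
Lemma \ref{L:blow} now gives
\[
c\le F_e^\perp(X+g(\omega')\eta\otimes\eta+2\gamma\Id,\omega')\le c'+2C_0\gamma,
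\]
which is false for small $\gamma$. Finally, if $d=2$, then $\eta\otimes\eta$ is determined by $e$, so the limit does not depend on the sequence.
\end{proof}

The compactness argument in the next proof appears in \cite{M}, where it is attributed to I.~C.~Kim.

\begin{corollary}\label{C:finite}
For each $M\ge1$, the following set is finite:
\[
E_M=\{e\in S^{d-1}: F^+(e,X)-F^-(e,X)\ge M^{-2}\text{ for some }\|X\|\le M^2\}.
\]
\end{corollary}

\begin{proof}
Otherwise there are $e_j\in E_M$ as in Theorem \ref{T:disc}(a) whose matrices $X_j$ converge to some $X$. The operators $F^\pm$ are uniformly Lipschitz in $X$, so both $F^+(e_j,X_j)$ and $F^-(e_j,X_j)$ converge to $\Fb^\eta(e,X)$. This contradicts $e_j\in E_M$.
\end{proof}

\section{Comparison Principle}\label{S:comp}

All constants in this section depend only on $d,\lambda,\Lambda$. We say that $\varphi$ \emph{touches $u$ from above at $\zeta_0$ with radius $r$} if $\overline B_r(\zeta_0)$ lies in the interior of the domain of $u$, $u\le\varphi$ on this ball, and $u(\zeta_0)=\varphi(\zeta_0)$. Touching from below is defined similarly.

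\subsection{A Quantitative Theorem on Sums}

\begin{lemma}\label{L:sums}
There are $C,\gamma_0>0$ with the following property. Let $U_1$ and $-U_2$ be upper semi-continuous on $\overline B_{10}\subset\R^n\times\R^2$, vanish at $0$, and satisfy
\[
U_1(\zeta)-U_2(\zeta')\le|\zeta-\zeta'|^2.
\]
Let $G:\Sym_n\to\R$ be uniformly elliptic with constants $\lambda,\Lambda$, let $|G(0)|\le1$, and let $0<\gamma<\gamma_0$. Then there are $\zeta_0\in B_5$, $Y\in\Sym_n$, and a quadratic polynomial $P$, with $|DP(\zeta_0)|+\|Y\|\le C$, such that one of the following holds:
\begin{itemize}
\item[(a)] $P$ touches $U_1$ from above at $\zeta_0$ with radius $\gamma^C$, $D^2P=Y\oplus4\Id$, and $G(Y)\le C\gamma$;
\item[(b)] $P$ touches $U_2$ from below at $\zeta_0$ with radius $\gamma^C$, $D^2P=Y\oplus(-4\Id)$, and $G(Y)\ge-C\gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{Step 1: An intermediate solution.} Identify $\R^n$ with $\R^n\times\{0\}$. For $z\in\overline B_1\subset\R^n$, set
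\[
w_1(z)=\max_\zeta\big(U_1(\zeta)-2|\zeta-z|^2\big),\qquad w_2(z)=\min_\zeta\big(U_2(\zeta)+2|\zeta-z|^2\big).
\]
These functions are $C$-Lipschitz, with $D^2w_1\ge-4\Id$ and $D^2w_2\le4\Id$. Since $|\zeta-\zeta'|^2\le2|\zeta-z|^2+2|\zeta'-z|^2$, we have
\[
-2|z|^2\le w_1\le w_2\le2|z|^2.
\]
Since $U_1(\zeta)\le|\zeta|^2$, a maximizer in the definition of $w_1(z)$ satisfies $|\zeta|\le4|z|$.

Let $g$ solve $G(D^2g)=0$ in $B_1$ with $g=w_1$ on $\partial B_1$. By comparison,
\begin{equation}\label{E:between}
w_1-C(1-|z|^2)\le g\le w_2+C(1-|z|^2).
\end{equation}
We show that (a) holds if $g(0)\le0$. If $g(0)\ge0$, the same argument applied to $-w_2$ and $-g$ gives (b).

\textbf{Step 2: A regular contact point.} Let $z_1$ maximize $w_1-g-\gamma|z|^2$ over $\overline B_1$. The maximum is nonnegative, so \eqref{E:between} implies that $B_{2\varrho}(z_1)\subset B_1$ with $\varrho=\gamma/C$. Put
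\[
f=w_1-g-\gamma|z|^2-\gamma|z-z_1|^2.
\]
This is a supremum of functions of the form $l-(2+2\gamma)|z|^2-g$ with $l$ affine. Hence $\mathcal P^+(D^2f)\ge-C$. For $|\xi|\le\gamma\varrho/2$, the maximum points of $f+\langle\xi,\cdot\rangle$ lie in $\overline B_{\varrho/2}(z_1)$. By Lemma \ref{L:ABP}, they fill a set of measure at least $\gamma^{2n}/C$.

Apply (E3) of Appendix \ref{A:tech} to $g$, rescaled to $B_{2\varrho}(z_1)$. We find that at one of these maximum points, $z_0$, there is a quadratic polynomial $P_0$ with
\[
|g-P_0|\le\gamma^{-C}|z-z_0|^3\quad\text{in }B_{2\varrho}(z_1).
\]
Necessarily $G(D^2P_0)=0$. After enlarging $C$, we have $g\le P_0+\gamma|z-z_0|^2$ for $|z-z_0|\le\gamma^C$. So $w_1$ is touched from above at $z_0$, with radius $\gamma^C$, by a quadratic $P_1$ with Hessian $Y=D^2P_0+6\gamma\Id$. Then $G(Y)\le C\gamma$ and $Y\ge-4\Id$, and together these give $\|Y\|\le C$. Also $|DP_1(z_0)|\le C$, because $w_1$ is Lipschitz.

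\textbf{Step 3: Conclusion.} Let $\zeta_0$ be a maximizer in the definition of $w_1(z_0)$. If $\zeta=\zeta_0+(z',\zeta'')$ with $|(z',\zeta'')|\le\gamma^C$, then
\[
U_1(\zeta)\le w_1(z_0+z')+2|\zeta-z_0-z'|^2\le P_1(z_0+z')+2|\zeta_0-z_0+(0,\zeta'')|^2,
\]
with equality at $\zeta_0$. Take $P(\zeta)$ to be the right side.
\end{proof}

\subsection{Doubling Variables}
Let $\mathscr E$ be the class of upper semi-continuous $u:\R^d\times[0,\infty)\to\R$ such that, whenever $u-\varphi$ has a local maximum at a positive time and $\varphi\in C^2$,
\begin{equation}\label{E:class}
\varphi_t\le C_0\|X\|,\quad\text{and}\quad\varphi_t\le C_0\|\tilde X_{\hat p}\|\ \text{ if }p\ne0,
\end{equation}
where $p=D\varphi$ and $X=D^2\varphi$. By \eqref{E:bound}, $\mathscr E$ contains the subsolutions, and the negatives of the supersolutions, of every equation satisfying (i)--(iii). It is closed under finite upper half-relaxed limits.

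Given $u_0\in UC(\R^d)$, define
\[
\sigma(\delta)=\delta+\sup\big\{|u_0(x)-u_0(y)|:|x-y|\le(1+2\sqrt{2C_0})\delta\big\}.
\]
A \emph{paraboloid} is a function $\varphi_1(x)+\varphi_2(t)$, where $\varphi_1,\varphi_2$ are polynomials of degree at most two. All three homogenization theorems rest on the next proposition. Note that the number $M$ in it does not depend on $E$ or $h$.

\begin{prop}\label{P:double}
There are $A\ge1$ and $\delta_0>0$ with the following property. Let $u,-v\in\mathscr E$ satisfy $u(\cdot,0)\le u_0\le v(\cdot,0)$. Suppose that $\sigma(\delta)\le\delta_0$ and
\[
u(x_*,t_*)-v(x_*,t_*)\ge5\sigma(\delta)\quad\text{for some }x_*\in\R^d,\ t_*\le\delta^{-1}.
\]
Put $M=\delta^{-A}$, $u^\flat=\arctan(u-v(x_*,t_*))$, and $v^\flat=\arctan(v-v(x_*,t_*))$. Let $h,\kappa\in(0,1]$, and let $E\subset S^{d-1}$ be a set whose points are at mutual distance at least $\kappa$.

Then there is a $p\in\R^d$ with
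\[
M^{-1}\le|p|\le M,\qquad\dist(\hat p,E)\ge\kappa/M,
\]
for which the following holds. Let $e\in S^{d-1}$, and let $G:\Sym_d\to\R$ satisfy (ii) and (iii) for this $e$. Then there are a paraboloid $\varphi$ and a point $(x_0,t_0)$ with
\[
|x_0-x_*|\le M/h,\qquad|D\varphi(x_0,t_0)-p|\le h,\qquad\|D^2\varphi\|,\ |\varphi_{tt}|\le M,
\]
such that either
\begin{itemize}
\item[(a)] $\varphi$ touches $u^\flat$ from above at $(x_0,t_0)$ with radius $h/M$, and $\varphi_t(x_0,t_0)\ge G(D^2\varphi)+M^{-1}$; or
\item[(b)] $\varphi$ touches $v^\flat$ from below at $(x_0,t_0)$ with radius $h/M$, and $\varphi_t(x_0,t_0)\le G(D^2\varphi)-M^{-1}$.
\end{itemize}
\end{prop}

\begin{proof}
\textbf{Step 1: The maximum point.} Write $\sigma=\sigma(\delta)\geq\delta$. We have $u^\flat,-v^\flat\in\mathscr E$ and, if $\delta_0$ is small, $(u^\flat-v^\flat)(x_*,t_*)\ge4\sigma$. By Lemma \ref{L:barrier},
\begin{equation}\label{E:initial}
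u^\flat(x,t)-v^\flat(y,s)\le\sigma\quad\text{if }|x-y|\le\delta\text{ and }t,s\le\delta^2.
\end{equation}
Let $\psi$ be the function associated with $E$ in Lemma \ref{L:gauge}. Put $\phi=64\delta^{-4}\psi^4\in C^2(\R^d)$ and $\vartheta(y)=h\delta^{10}(1+|y-x_*|^2)^{1/2}$. The function
\[
u^\flat(x,t)-v^\flat(y,s)-\vartheta(y)-\phi(x-y)-64\delta^{-4}(t-s)^2-\delta^2t
\]
attains its maximum over $(\R^d\times[0,\infty))^2$ at some $(\bar x,\bar t,\bar y,\bar s)$, and this maximum is at least $2\sigma$. Each penalty term is then at most $4$. Writing $\xi=\bar x-\bar y$, we get
\[
|\xi|\le\delta,\qquad|\bar t-\bar s|\le\delta^2/4,\qquad|\bar y-x_*|\le4h^{-1}\delta^{-10}.
\]
By \eqref{E:initial}, $\bar t,\bar s\ge3\delta^2/4$. Set $p=D\phi(\xi)$, $b=128\delta^{-4}(\bar t-\bar s)$, and $a=b+\delta^2$.

\textbf{Step 2: The normal avoids $E$.} Freeze one pair of variables at a time and use the first inequality in \eqref{E:class}. This gives
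\[
\delta^2=a-b\le C\delta^{-4}|\xi|^2+C\delta^{10}.
\]
Hence $|\xi|\ge\delta^3/C$ and $\delta^5/C\le|p|\le C\delta^{-1}$.

Now use the second inequality in \eqref{E:class}. The term of $D^2\phi(\xi)$ containing $D\psi\otimes D\psi$ has no part tangential to $\hat p$. So the tangential part of $D^2\phi(\xi)$ has norm at most $C\delta^{-2}|\xi|\|D^2\psi(\xi)\|$. The term $\vartheta$ turns the normal by at most $C\delta^5$, and $\|D^2\phi(\xi)\|\le C\delta^{-2}$. Therefore
\[
\delta^2\le C\delta^{-2}|\xi|\|D^2\psi(\xi)\|+C\delta^3.
\]
Thus $|\xi|\|D^2\psi(\xi)\|\ge\delta^4/C$, and Lemma \ref{L:gauge} gives $\dist(\hat p,E)\ge\kappa\delta^6/C$.

\textbf{Step 3: Rescaling.} Let $m=C\delta^{-4}$ with $C$ large, and let $r=h\delta^7$ and $\gamma=\delta^7$. For $\zeta\in\overline B_{10}\subset\R^d\times\R$, define
\begin{align*}
mr^2U_1(\zeta)&=u^\flat((\bar x,\bar t)+r\zeta)-u^\flat(\bar x,\bar t)-r\langle(p,a),\zeta\rangle,\\
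mr^2U_2(\zeta)&=(v^\flat+\vartheta)((\bar y,\bar s)+r\zeta)-(v^\flat+\vartheta)(\bar y,\bar s)-r\langle(p,b),\zeta\rangle.
\end{align*}
Maximality and Taylor's formula give $U_1(\zeta)-U_2(\zeta')\le|\zeta-\zeta'|^2$. Write $\R^d\times\R=\eperp\times\R^2$, and apply Lemma \ref{L:sums} to the operator
\[
Y\mapsto m^{-1}\big(G(mY)-\tfrac12(a+b)\big).
\]

In case (a) of the lemma, undoing the scaling gives a paraboloid $\varphi$ that touches $u^\flat$ from above with radius $r\gamma^C$. It satisfies $D^2\varphi=m(Y+4e\otimes e)$ and $\varphi_{tt}=4m$. At the contact point,
\[
|D\varphi-p|+|\varphi_t-a|\le Cmr\le Ch\delta^3,
\]
and
\[
G(D^2\varphi)=G(mY)\le a-\tfrac12\delta^2+Cm\gamma\le\varphi_t-\tfrac14\delta^2.
\]
In case (b) we obtain the symmetric statement for $v^\flat+\vartheta$. To remove $\vartheta$, subtract from $\varphi$ the first order Taylor polynomial of $\vartheta$ at the contact point $x_0$, and also $h\delta^{10}|x-x_0|^2$. This changes $D\varphi(x_0,t_0)$ and $D^2\varphi$ by at most $2h\delta^{10}$. All the asserted bounds follow if $A$ is large and $\delta_0$ is small.
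\end{proof}

\subsection{Proof of Theorem \ref{T:hom}}

\begin{prop}\label{P:comparison}
Let $u,-v\in\mathscr E$ satisfy $u(\cdot,0)\le u_0\le v(\cdot,0)$ with $u_0\in UC(\R^d)$. Suppose that $u_t\le F^+(Du,D^2u)$ and $v_t\ge F^-(Dv,D^2v)$ at contact points with nonzero gradient. Then $u\le v$.
\end{prop}

\begin{proof}
Otherwise Proposition \ref{P:double} applies for some $\delta$. Take $E=E_M$, which is finite by Corollary \ref{C:finite} and hence $\kappa$-separated for some $\kappa$. For each $h$ we obtain a vector $p_h$. Choose $e=\hat p_h$ and $G=F^+(p_h,\cdot)$, and let $p_h'$ and $X_h$ be the gradient and Hessian of the resulting paraboloid at its contact point.

Since $F^\pm$ are geometric, $u^\flat$ and $v^\flat$ satisfy the same inequalities as $u$ and $v$. Using $F^-\le F^+$, the two alternatives give
\[
F^+(p_h',X_h)\ge F^-(p_h,X_h)+M^{-1}\quad\text{or}\quad F^+(p_h,X_h)\ge F^-(p'_h,X_h)+M^{-1}.
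\]
Let $h\to0$ along a subsequence. By semi-continuity, $F^+(p,X)-F^-(p,X)\ge M^{-1}$ for some $(p,X)$ with $M^{-1}\le|p|\le M$, $\|X\|\le M$, and $\hat p\notin E_M$. Dividing by $|p|$ contradicts the definition of $E_M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:hom}]
By \eqref{E:sandwich}, Proposition \ref{P:comparison} applies to the upper envelope of any solution of \eqref{E:eff} and the lower envelope of any other. This gives (a). By Lemma \ref{L:barrier}, $u^\pm(\cdot,0)=u_0$. Propositions \ref{P:relaxed} and \ref{P:comparison} then give $u^+\le\bar u\le u^-$, which is (b).
\end{proof}

\section{Perturbed Test Functions with Nonsmooth Correctors}\label{S:test}

In this section $F(p,X,y)$, $y\in\R^d$, is any operator satisfying (i)--(iii) and (vi). Since $F(p,X,y)=|p|F(\hat p,X/|p|,y)$, assumption (vi) extends to
\begin{equation}\label{E:lip}
|F(p,X,y)-F(e,X,y')|\le C\|X\|(|p-e|+|y-y'|)\quad\text{if }|e|=1,\ |p-e|\le\tfrac12.
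\end{equation}
Given $\gamma\in(0,1)$ and $K,\ell\ge1$, we use the abbreviations
\begin{equation}\label{E:param}
R_0=\frac{2\ell}{\sqrt\gamma}+1,\qquad\rho=\frac\gamma K,\qquad S=\frac{K\ell}\gamma,\qquad\theta=\frac{\sqrt\gamma}S.
\end{equation}
Note that $S^{-2}\le\theta\le\rho\le\gamma$ and $R_0\le3S$.

\begin{definition}\label{D:corr}
Let $m>0$ and $\|X\|\le m$. A continuous function $V$ on $\overline B_{R_0}\subset\eperp$ is an \emph{$(m,\gamma,K,\ell)$-corrector at $(e,X,y_1)$ with constant $c_0$} if
\begin{itemize}
\item $F(e,X+D^2V,y_1+z)=c_0$ in $B_{R_0}$;
\item $\osc V\le m\ell^2$;
\item on each ball of radius $1/2$ in $B_{R_0}$, $V-l$ is $mK$-Lipschitz for some linear $l$.
\end{itemize}
\end{definition}

The first lemma says that $c_0$ is stable under perturbations of the medium of size $\rho$.

\begin{lemma}\label{L:stab}
Let $V$ be as in Definition \ref{D:corr}. Let $W:\overline B_{R_0}\to\R$ be upper semi-continuous, with $W(0)=0$ and $W\le m\ell^2$. Suppose that
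\begin{equation}\label{E:approx}
c\le F(e,X+D^2\chi(z),y_1+z)+C_1\big(m\gamma+\rho\|D^2\chi(z)\|\big)
\end{equation}
whenever $\chi\in C^2$ and $W-\chi$ has a local maximum at a point $z\in B_{R_0}$ with $W(z)\ge-3m\ell^2$ and $|D\chi(z)|\le20mK\ell^2$. Then $c\le c_0+Cm\gamma$, where $C$ also depends on $C_1$.
\end{lemma}

\begin{proof}
Let $z_1$ maximize $W-V-m\gamma|z|^2$. Comparing with $z=0$ gives $\gamma|z_1|^2\le2\ell^2$, so $|z_1|\le R_0-1$. Let $l$ be the linear function associated with $B=\overline B_{1/2}(z_1)$. Then $|Dl|=\osc_Bl\le m\ell^2+mK$. Put
\[
\tilde W=W-l-m\gamma|z|^2-m\gamma|z-z_1|^2,\qquad\tilde V=V-l,\qquad\mu=32mK^2/\gamma.
\]
Let $(z,z')$ maximize $\tilde W(z)-\tilde V(z')-\frac\mu2|z-z'|^2$ over $B\times B$. Compare with $(z_1,z_1)$, and use the choice of $z_1$ and the Lipschitz bound on $\tilde V$. We obtain
\[
m\gamma|z-z_1|^2+\tfrac\mu2|z-z'|^2\le mK|z-z'|.
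\]
Hence $|z-z'|\le2mK/\mu=\rho/16$ and $|z-z_1|\le1/8$, so both points are interior. Moreover,
\[
W(z)-V(z)\ge\tilde W(z)-\tilde V(z')-m\gamma\ge\tilde W(z_1)-\tilde V(z_1)-m\gamma\ge-V(0)-m\gamma,
\]
so $W(z)\ge-2m\ell^2$.

Let $Y,Y'$ be the matrices given by (E4) of Appendix \ref{A:tech}. The corresponding limiting jet of $W$ at $z$ has Hessian $Y+4m\gamma\Id$ and gradient of norm at most
\[
\mu|z-z'|+|Dl|+2m\gamma(R_0+\tfrac18)\le11mK\ell^2.
\]
Both side conditions in the hypothesis hold strictly, so \eqref{E:approx} passes to this jet. Using (vi), then (iii) and the equation for $V$, we get
\begin{align*}
c&\le F(e,X+Y,y_1+z')+C(m\gamma+\rho\|Y\|)\\
&\le c_0-\lambda\tr(Y'-Y)+C(m\gamma+\rho\|Y\|).
\end{align*}
By \eqref{E:matrix}, $C\rho\|Y\|-\lambda\tr(Y'-Y)\le C\mu\rho^2$. Since $\mu\rho^2=32m\gamma$, the proof is complete.
\end{proof}

\begin{prop}\label{P:test}
Let $V$ be as in Definition \ref{D:corr}, and let $u$ be an upper semi-continuous subsolution of the equation in \eqref{E:eps}. Suppose that a paraboloid $\varphi$, with $D^2\varphi=X$ and $|\varphi_{tt}|\le m$, touches $u$ from above at $(x_0,t_0)$ with radius $r\le1$. Assume that $(C_1+1)\gamma\le1/2$ and
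\begin{equation}\label{E:hyp}
|\ep^{-1}x_0-y_1|\le\rho,\qquad|D\varphi(x_0,t_0)-e|\le C_1\theta,\qquad30\ep S^4\le\min\{r,m^{-1}\}.
\end{equation}
Then $\varphi_t(x_0,t_0)\le c_0+Cm\gamma$, where $C$ also depends on $C_1$. If instead $\varphi$ touches a supersolution from below, then $\varphi_t(x_0,t_0)\ge c_0-Cm\gamma$.
\end{prop}

\begin{proof}
For $z\in\overline B_{R_0}\subset\eperp$, define
\[
W(z)=\max_{|s|\le2,\ |t-t_0|\le2\ep\ell}\left\{\frac{(u-\varphi)(x_0+\ep(z+se),t)-m(t-t_0)^2}{\ep^2}-mS^2s^2\right\}.
\]
All points involved are within $7\ep S\le r$ of $(x_0,t_0)$. Hence $W\le0=W(0)$.

Let $\chi$ and $z$ be as in Lemma \ref{L:stab}, put $Y=D^2\chi(z)$, and let $(s,t)$ be a maximizer for $W(z)$. From $W(z)\ge-3m\ell^2$ we get $|s|\le\sqrt3\rho$ and $|t-t_0|\le\sqrt3\ep\ell$, so the maximizer is interior. Thus $\varphi+m(t-t_0)^2+\ep^2(\chi(z)+mS^2s^2)$, as a function of $(x_0+\ep(z+se),t)$, is an upper test function for $u$. Its gradient $p'$ satisfies
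\[
|p'-D\varphi(x_0,t_0)|\le\ep m(R_0+2+20K\ell^2+4S^2)\le30\ep mS^2\le\theta.
\]
The equation for $u$ gives
\[
\varphi_t(x_0,t_0)-6m\ep\ell\le F\big(p',\ X+Y+2mS^2e\otimes e,\ \ep^{-1}x_0+z+se\big).
\]
By (iii), dropping the term $2mS^2e\otimes e$ costs at most $2\Lambda mS^2|\hat p'-e|^2\le CmS^2\theta^2=Cm\gamma$. By \eqref{E:lip}, replacing $p'$ by $e$ and the last argument by $y_1+z$ then costs at most $C\rho(m+\|Y\|)$. Finally, $\ep\ell\le\gamma$. So \eqref{E:approx} holds with $c=\varphi_t(x_0,t_0)$, and Lemma \ref{L:stab} applies. For supersolutions, use the operator $-F(-p,-X,y)$.
\end{proof}

\section{Rate of Convergence in Periodic Media}\label{S:per}

We now work under the assumptions of Theorem \ref{T:rate}. They imply (iv) and, by Proposition \ref{P:ex}, also (v).

Let $k\in\Z^d$ be primitive, and put $q=|k|$ and $e=\hat k$. The lattice $\Gamma=\Z^d\cap\eperp$ has covolume $q$ in $\eperp$. Let $1\le\ell_1\le\dots\le\ell_n$ be its successive minima. Minkowski's second theorem \cite[Chapter VIII]{Ca} gives $\ell_1\cdots\ell_n\le Cq$. Hence
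\begin{equation}\label{E:mink}
\ell_n\le Cq,\qquad\text{and}\qquad\ell_{n-1}\le C\sqrt q\quad\text{if }n\ge2.
\end{equation}
Since $\langle\Z^d,e\rangle=q^{-1}\Z$, we also have
\begin{equation}\label{E:dense}
\dist(y',\,y+\eperp+\Z^d)<1/q\quad\text{for all }y,y'\in\R^d.
\end{equation}

\subsection{Correctors in Rational Directions}
Let $\alpha\in(0,1)$ be the Krylov--Safonov exponent in (E1) of Appendix \ref{A:tech}. The point of the next proposition is that the longest period $\ell_n$ does not enter the local estimate.

\begin{prop}\label{P:corr}
For every $y_1\in\R^d$, $\|X\|\le m$, and $\gamma\in(0,1)$, there is an $(m,\gamma,K,\ell)$-corrector at $(e,X,y_1)$ with constant $F_e^\perp(X,y_1)$, where $K=Cq^{1-\alpha/2}$ and $\ell=C\ell_n$.
\end{prop}

\begin{proof}
On $\eperp$ the cell problem is uniformly elliptic and $\Gamma$-periodic. So it has a continuous $\Gamma$-periodic solution $V$ for some constant $c_0$ \cite{Ev}. Recentering $V$ at a maximum and at a minimum point shows that $c^-\le c_0\le c^+$. Thus $c_0=F_e^\perp(X,y_1)$.

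We have $\mathcal P^+(D^2V)\ge-2C_0m$ and $\mathcal P^-(D^2V)\le2C_0m$. By (E1), for every affine $l$ and $0<r\le R$,
\begin{equation}\label{E:KS}
\osc_{B_r(z)}(V-l)\le C(r/R)^\alpha\Big(\osc_{B_R(z)}(V-l)+mR^2\Big).
\end{equation}
The function $V$ takes all its values in $B_{n\ell_n}$. Taking $l=0$, $r=n\ell_n$, and $R$ a large multiple of $r$, we get $\osc V\le Cm\ell_n^2$.

We claim that for each $z$ there is an affine $l$ with
\begin{equation}\label{E:local}
\osc_{B_1(z)}(V-l)\le Cmq^{1-\alpha/2}.
\end{equation}
If $n=1$, this follows from $|V''|\le Cm$. Let $n\ge2$. Let $\Pi$ be the span of $n-1$ independent vectors of $\Gamma$ of length at most $\ell_{n-1}$, and let $\nu\in\eperp$ be a unit normal to $\Pi$. Define
\[
V^+(s)=\max_{\Pi+s\nu}V,\qquad V^-(s)=\min_{\Pi+s\nu}V,\qquad D=\sup_\R(V^+-V^-)<\infty.
\]
Testing $V$ with functions of $\langle z,\nu\rangle$ shows that $(V^+)''\ge-Cm$ and $(V^-)''\le Cm$. On the interval of length $2R$ centered at $\langle z,\nu\rangle$, let $l$ be the affine function that agrees with $V^+$ at the endpoints. On this interval,
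\[
l-D-CmR^2\le V^-\le V^+\le l+CmR^2.
\]
Regard $l$ as a function on $\eperp$ that is constant along $\Pi$. Then \eqref{E:KS} gives
\begin{equation}\label{E:KS2}
\osc_{B_r(z)}(V-l)\le C(r/R)^\alpha(D+mR^2).
\end{equation}
Every value of $V$ on $z+\Pi$ is attained in $(z+\Pi)\cap B_{n\ell_{n-1}}(z)$, and $l$ is constant there. Take $r=n\ell_{n-1}$ and $R$ a large multiple of $r$, and then take the supremum over $z$. This gives $D\le\frac12D+Cm\ell_{n-1}^2$. Now \eqref{E:KS2} with $r=1$ and $R=\ell_{n-1}$ bounds the left side of \eqref{E:local} by $Cm\ell_{n-1}^{2-\alpha}$. The claim follows from \eqref{E:mink}.

Finally, apply the gradient estimate (E2) to $V-l+\frac12\langle X(\cdot-z),\cdot-z\rangle$ in $B_1(z)$. It shows that $V-l$ is $Cmq^{1-\alpha/2}$-Lipschitz in $B_{1/2}(z)$.
\end{proof}

From now on we take $\gamma=q^{-\alpha/3}$. If $q$ exceeds a constant, the parameters \eqref{E:param} then satisfy
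\begin{equation}\label{E:perparam}
\rho=C^{-1}q^{-1+\alpha/6}\ge\frac1q,\qquad\theta\ge\frac1{Cq\ell_n},\qquad S\le Cq^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:disc}(b)]
The first inequality is \eqref{E:sandwich}. For the second, we may assume that $q$ is large and $m=\|X\|>0$. Given $y,y'$, use \eqref{E:dense} to choose $y_1\in y+\eperp+\Z^d$ with $|y_1-y'|\le\rho$. Let $V$ and $V'$ be the correctors at $y_1$ and $y'$. By (vi), $W=V'-V'(0)$ satisfies \eqref{E:approx} with $c=F_e^\perp(X,y')$. Lemma \ref{L:stab} gives $F_e^\perp(X,y')\le F_e^\perp(X,y)+Cm\gamma$.
\end{proof}

\subsection{Best Approximations}
By \eqref{E:hyp} and \eqref{E:perparam}, the corrector of $\hat k$ can be used for normals within $C/(q\ell_n)$ of $\hat k$. Best approximations achieve exactly this accuracy. The link between best approximations and projected lattices is well known in Diophantine approximation; see for instance \cite{ChCh}.

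\begin{lemma}\label{L:best}
For every $e'\in S^{d-1}$ and every large $Q$, there is a primitive $k\in\Z^d$ with $q=|k|\le Q$ such that
\[
|e'-\hat k|\le C\min\big\{Q^{-1/n},\ (q\ell_n)^{-1}\big\}.
\]
\end{lemma}

\begin{proof}
Choose $k$ to minimize $\Delta=\dist(k,\R e')$ over $k\in\Z^d$ with $0<|k|\le Q$. We may take $k$ primitive with $\langle k,e'\rangle\ge0$. Then $|e'-\hat k|\le\sqrt2\Delta/q$, and Minkowski's convex body theorem gives $\Delta\le CQ^{-1/n}$.

Let $\pi$ be the orthogonal projection onto $\langle k\rangle^\perp$. The dual lattice of $\Gamma$ is $\pi\Z^d$. Suppose that $0<|\pi j|<\Delta/2$ for some $j\in\Z^d$. Subtracting an integer multiple of $k$, we may write $j=\pi j+sk$ with $|s|\le1/2$. Then $0<|j|\le\Delta/2+q/2\le Q$ and $\dist(j,\R e')<\Delta$, contrary to the choice of $k$. So nonzero dual vectors have length at least $\Delta/2$. By Mahler's transference theorem \cite[Chapter VIII]{Ca}, the product of $\ell_n$ and the first minimum of the dual lattice is at most $C$. Hence $\Delta\ell_n\le C$.
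\end{proof}

\subsection{Proof of Theorem \ref{T:rate}}
By homogeneity we may assume that $\Lip(u_0)\le1$, so that $\sigma(\delta)\le C\delta$. Let $\delta$ be small, depending on $d,\lambda,\Lambda,L$, and set
\[
M=\delta^{-A},\quad N=M^{9/\alpha},\quad\kappa=N^{-2},\quad Q=(MN)^{2n},\quad h=M^{-1}Q^{-2}.
\]
Define $\beta\in(0,1)$ by $Q^{-12}=\delta^{1/\beta}$. It depends only on $d,\lambda,\Lambda$. We claim that
\begin{equation}\label{E:cauchy}
(u^\ep)^*-(u^{\ep'})_*<5\sigma(\delta)\quad\text{in }\R^d\times[0,\delta^{-1}]\qquad\text{if }\ep,\ep'\le Q^{-12}.
\end{equation}

Suppose not. The set $E=\{\hat j:j\in\Z^d,\ 0<|j|\le N\}$ is $\kappa$-separated, because two nonparallel integer vectors span a parallelogram of area at least $1$. Let $p$ be given by Proposition \ref{P:double}, and let $k$ be given by Lemma \ref{L:best} with $e'=\hat p$. Then $|\hat p-\hat k|\le C(MN)^{-2}<\kappa/M$. Hence $\hat k\notin E$, so $N<q\le Q$ and $\gamma\le M^{-3}$. In Proposition \ref{P:double}, choose
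\[
e=\hat k,\qquad G(X)=|p|\,F_e^\perp(X/|p|,0).
\]

Assume that alternative (a) holds. Then $\varphi/|p|$ touches the subsolution $u^\flat/|p|$ from above with radius $r=h/M$. Put $X=D^2\varphi/|p|$ and $m=M/|p|\le M^2$. By \eqref{E:dense} and \eqref{E:perparam}, there is a $y_1\in\eperp+\Z^d$ within distance $\rho$ of $\ep^{-1}x_0$. The corrector at $(e,X,y_1)$ has constant $F_e^\perp(X,0)$. Since $q\ell_n\le CQ^2$,
\[
\big||p|^{-1}D\varphi(x_0,t_0)-e\big|\le Q^{-2}+\frac C{q\ell_n}\le C\theta.
\]
Also,
\[
30\ep S^4\le CQ^{-4}\le M^{-2}Q^{-2}\le\min\{r,m^{-1}\}.
\]
Thus \eqref{E:hyp} holds, and Proposition \ref{P:test} gives
\[
\varphi_t(x_0,t_0)\le G(D^2\varphi)+CM\gamma\le G(D^2\varphi)+CM^{-2}.
\]
For small $\delta$ this contradicts (a). Alternative (b) is excluded in the same way, with $\ep'$ in place of $\ep$. This proves \eqref{E:cauchy}.

Send one of $\ep,\ep'$ to zero in \eqref{E:cauchy} and use Theorem \ref{T:hom}. We find that $|u^\ep-\bar u|\le C\ep^\beta$ at $t=1$ for all small $\ep$. For the remaining $\ep$, the same bound follows from Lemma \ref{L:barrier}.

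Finally, for $\tau>0$, the function $\tau^{-1}u^\ep(\tau x,\tau^2t)$ solves \eqref{E:eps} with parameter $\ep/\tau$, with $1$-Lipschitz data, and with the operator $\tau F(p,X/\tau,y)$. This operator satisfies (i)--(iii) and (vi) with the same constants. Therefore $|u^\ep-\bar u|\le C\tau(\ep/\tau)^\beta$ at time $\tau^2$. \qed

\section{Random Media}\label{S:ran}

\subsection{Correctors on Large Balls}
Under the assumptions of Theorem \ref{T:random}, the restriction of $F(e,\cdot,\cdot)$ to $\eperp$ is a stationary, uniformly elliptic operator with a finite range of dependence. Let $\Fb(e,\cdot)$ be its homogenized operator \cite{CSW}. It is deterministic and satisfies (ii) and (iii). We extend it to $p\ne0$ by homogeneity.

For $\|X\|\le m$, $y\in\R^d$, and $R\ge1$, let $V$ solve
\[
F(e,X+D^2V,y+z)=\Fb(e,X)\ \text{ in }B_R\subset\eperp,\qquad V=0\ \text{ on }\partial B_R.
\]
There are $\alpha_1\in(0,1)$ and $C$, depending only on $d,\lambda,\Lambda$, such that
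\begin{equation}\label{E:AS}
\mathbb P\Big(\sup_{B_R}|V|\ge CmR^{2-\alpha_1}\Big)\le C\exp(-R^{1/2}).
\end{equation}
For $n\ge2$ this is \cite[Theorem 1.1]{AS}, applied in the unit ball with zero data to the operator $(\lambda m)^{-1}(\Fb(e,X)-F(e,X+mY,y+z))$, which is bounded by $2C_0/\lambda$ at $Y=0$. For $n=1$ the equation reads $V''=g$, where $g$ is stationary with range of dependence $1$ and $|g|\le Cm$. The constant $\Fb(e,X)$ is the one for which $g$ has mean zero. Then \eqref{E:AS} holds with $\alpha_1=1/5$, by Hoeffding's inequality applied separately to the even and odd unit intervals.

Call $(e,X,y)$ \emph{good} if the event in \eqref{E:AS} does not occur. Set
\[
\gamma=R^{-\alpha_1/2},\qquad\ell=R\sqrt\gamma/4,\qquad K=R^2.
\]
Then $R_0=R/2+1$, $\rho\ge R^{-3}$, $\theta\ge R^{-4}$, and $S\le R^4$. If $R$ is large and $(e,X,y)$ is good, then (E2) shows that $V$ is an $(m,\gamma,K,\ell)$-corrector at $(e,X,y)$ with constant $\Fb(e,X)$.

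\begin{lemma}\label{L:holder}
For $e,e'\in S^{d-1}$, we have $|\Fb(e,X)-\Fb(e',X)|\le C\|X\||e-e'|^{\alpha_1/8}$.
\end{lemma}

\begin{proof}
We may assume that $|e-e'|=R^{-4}$ with $R$ large, and that $m=\|X\|>0$. With positive probability, both $(e,X,0)$ and $(e',X,0)$ are good. Let $V,V'$ be the correctors. Let $O$ be a rotation with $Oe=e'$ and $\|O-\Id\|\le R^{-4}$. By (vi), $W(z)=V'(Oz)-V'(0)$ satisfies \eqref{E:approx} with $c=\Fb(e',X)$, because $|Oz-z|\le R^{-3}\le\rho$. Lemma \ref{L:stab} gives $\Fb(e',X)\le\Fb(e,X)+Cm\gamma$. Now exchange $e$ and $e'$.
\end{proof}

\subsection{Proof of Theorem \ref{T:random}}
By Lemma \ref{L:holder}, the proof of Proposition \ref{P:comparison} applies with $F^\pm=\Fb$ and $E=\emptyset$. So \eqref{E:eff} has a unique solution, which is continuous.

Let $\delta$ be small, and set $M=\delta^{-A}$, $m=2M^2$, $R=M^{10/\alpha_1}$, and $h=R^{-5}$. Then $\gamma=M^{-5}$. Choose $R^{-4}$-dense subsets of $S^{d-1}$, of $\{\|X\|\le m\}$, and of $B_{R^{37}}\subset\R^d$, each with at most $R^C$ points. Let $\mathcal G_\delta$ be the event that all triples $(e,X,y)$ from these nets are good. By \eqref{E:AS}, $\mathbb P(\mathcal G_\delta)\ge1-C\exp(-R^{1/4})$. We claim that on $\mathcal G_\delta$, for every $u_0$ with $\sigma(\delta)\le\delta_0$,
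\begin{equation}\label{E:ranest}
|u^\ep-\bar u|\le5\sigma(\delta)\quad\text{in }B_{1/\delta}\times[0,\delta^{-1}]\qquad\text{if }R^{-31}\le\ep\le R^{-30}.
\end{equation}

Suppose that $u^\ep-\bar u>5\sigma(\delta)$ at some point of this set. The other sign is symmetric. Apply Proposition \ref{P:double} to $(u^\ep)^*$ and $\bar u$ with $E=\emptyset$. Take $e$ in the net within $R^{-4}$ of $\hat p$, and $G(X)=|p|\Fb(e,X/|p|)$. In both alternatives,
\[
\big||p|^{-1}D\varphi(x_0,t_0)-e\big|\le2R^{-4},\qquad|x_0|<R^6.
\]
In alternative (b), the equation for $\bar u$ and Lemma \ref{L:holder} give $\varphi_t(x_0,t_0)\ge G(D^2\varphi)-CM\gamma$, which contradicts (b).

In alternative (a), choose $y_1$ in the net within $R^{-4}$ of $\ep^{-1}x_0$, and choose $X$ in the net with
\[
0\le X-|p|^{-1}D^2\varphi\le2R^{-4}\Id.
\]
Raising the Hessian of $\varphi/|p|$ to $X$ preserves the contact with $u^\flat/|p|$. Since $30\ep S^4\le30R^{-14}\le\min\{h/M,m^{-1}\}$, Proposition \ref{P:test} applies. It gives $\varphi_t(x_0,t_0)\le G(D^2\varphi)+CM^3\gamma$, which contradicts (a). This proves \eqref{E:ranest}.

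For small $\ep$, choosing $\delta$ so that $\ep=R^{-30}$ gives the quantitative statement. For the remaining $\ep$ it follows from Lemma \ref{L:barrier}. Finally, take $\delta=2^{-j}$. The intervals $[R^{-31},R^{-30}]$ cover all small $\ep>0$, and almost surely $\mathcal G_{2^{-j}}$ occurs for all large $j$, by the Borel--Cantelli lemma. So \eqref{E:ranest} gives almost sure convergence for all $u_0\in UC(\R^d)$ at once. \qed

\appendix

\section{Technical Lemmata}\label{A:tech}

\subsection{Elliptic Estimates}
We use the following results in $\R^n$. The first three are elementary when $n=1$.

\begin{itemize}
\item[(E1)] \cite[Proposition 4.10]{CC} There is an $\alpha(n,\lambda,\Lambda)\in(0,1)$ such that, if $v$ is continuous, $\mathcal P^+(D^2v)\ge-K$, and $\mathcal P^-(D^2v)\le K$ in $B_R$, then
\[
\osc_{B_r}v\le C(r/R)^\alpha\Big(\osc_{B_R}v+KR^2\Big)\quad\text{for }r\le R.
\]
\item[(E2)] \cite[Corollary 5.7 and Theorem 8.3]{CC} Let $F$ satisfy (ii), (iii), and (vi). If $v$ is continuous and $F(e,D^2v,y+z)=c$ in $B_1\subset\eperp$, then $|Dv|\le C(\osc_{B_1}v+|c|)$ in $B_{1/2}$.
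\item[(E3)] \cite[Lemma 5.2]{ASS}, following \cite{CS1}. There is an $\alpha_0(n,\lambda,\Lambda)>0$ with the following property. Let $G$ be uniformly elliptic with $|G(0)|\le1$, let $G(D^2g)=0$ and $|g|\le1$ in $B_1$, and let $t>1$. Then for every $z_0\in B_{1/2}$ outside a set of measure at most $Ct^{-\alpha_0}$, there is a quadratic polynomial $P$ with $|g-P|\le t|z-z_0|^3$ in $B_1$. (The paper \cite{ASS} has the standing assumption $G\in C^1$, but the proof of this lemma uses only ellipticity.)
\item[(E4)] \cite[Theorem 3.2]{CIL} Let $w_1$ and $-w_2$ be upper semi-continuous, and let $w_1(z)-w_2(z')-\frac\mu2|z-z'|^2$ have a local maximum at $(z,z')$. Then there are
\[
(\mu(z-z'),Y)\in\overline J^{2,+}w_1(z),\qquad(\mu(z-z'),Y')\in\overline J^{2,-}w_2(z')
\]
with $\|Y\|\le3\mu$ and $\langle Y\xi,\xi\rangle-\langle Y'\xi',\xi'\rangle\le3\mu|\xi-\xi'|^2$ for all $\xi,\xi'$.
\end{itemize}
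Taking $\xi=\xi'+Y\xi'/(6\mu)$ in (E4) gives $|Y\xi'|^2\le6\mu\langle(Y'-Y)\xi',\xi'\rangle$. This yields an inequality of the type introduced by Ishii and Lions \cite{IL}:
\begin{equation}\label{E:matrix}
Y\le Y',\qquad\|Y\|^2\le6\mu\tr(Y'-Y).
\end{equation}

We also need the ABP and weak Harnack inequalities for functions that may take the value $-\infty$.

\begin{lemma}\label{L:ABP}
Let $K>0$, and let $w$ be upper semi-continuous with values in $[-\infty,\infty)$.

(a) Suppose that $w$ is defined on a closed ball $\overline B\subset\R^n$ and $\mathcal P^+(D^2w)\ge-K$ in $B$. Let $\Sigma$ be the set of points that maximize $w+\langle\xi,\cdot\rangle$ over $\overline B$ for some $|\xi|\le R$. If $\Sigma\subset B$, then $|\Sigma|\ge|B_R|(\lambda/K)^n$.

(b) If $w\le0=w(0)$ and $\mathcal P^+(D^2w)\ge-K$ in $\R^n$, then $w$ is finite almost everywhere.
\end{lemma}

\begin{proof}
The sup-convolutions $w_j(z)=\max_{z'}(w(z')-j|z-z'|^2)$ are semiconvex and decrease to $w$.

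In (a), the corresponding sets $\Sigma_j$ eventually lie in any given neighborhood of the compact set $\Sigma$. For large $j$, $w_j$ satisfies the same differential inequality near $\Sigma_j$. The map $-Dw_j$ is Lipschitz on $\Sigma_j$ and has image $\overline B_R$. Almost everywhere on $\Sigma_j$ we have $-(K/\lambda)\Id\le D^2w_j\le0$. The area formula gives the bound for $\Sigma_j$, and hence for $\Sigma$.

In (b), $w_j\le0=w_j(0)$ and $\mathcal P^+(D^2w_j)\ge-K$. The weak Harnack inequality \cite[Theorem 4.8]{CC} bounds $\int_{B_R}|w_j|^{p_0}$ independently of $j$, for some $p_0>0$ and every $R$. Apply monotone convergence.
\end{proof}

\subsection{Barriers and Existence}
If $\Theta$ is smooth with $\Theta'>0$, then $u\mapsto\Theta(u)$ preserves the class $\mathscr E$, as well as sub- and supersolutions of geometric equations. This is seen by composing test functions with $\Theta^{-1}$.

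Given $u_0\in UC(\R^d)$ and $s>0$, there is a $K_s$ with $|u_0(x)-u_0(x')|\le s+K_s|x-x'|^2$. By \eqref{E:bound}, the functions
\[
u_0(x')\pm\big(s+K_s(|x-x'|^2+2C_0t)\big)
\]
are super- and subsolutions of both \eqref{E:eps} and \eqref{E:eff}. Perron's method with these barriers gives solutions in the sense of Section \ref{S:main}. It requires only degenerate ellipticity, not comparison or continuity of the operator; see \cite{CGG} and \cite[Section 4]{CIL}. No growth condition needs to be imposed on solutions, because of the following lemma.

\begin{lemma}\label{L:barrier}
If $u\in\mathscr E$ and $u(\cdot,0)\le u_0$ with $u_0$ continuous, then
\[
u(x_0,t_0)\le\max\{u_0(x):|x-x_0|^2\le2C_0t_0\}.
\]
\end{lemma}

\begin{proof}
Let $K>2C_0$, $R^2>Kt_0$, and $s>0$. Put $\chi=|x-x_0|^2+Kt$ and $g(\chi)=s/(R^2-\chi)$. The function $u-g(\chi)$ attains its maximum over $\{\chi<R^2,\ t\ge0\}$. At a maximum point with $t>0$, \eqref{E:class} would give $Kg'\le2C_0g'$, which is false. So the maximum is attained at $t=0$. Let $s\to0$, and then let $K\to 2C_0$ and $R^2\to2C_0t_0$.
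\end{proof}

\section{Construction of the Penalization}\label{A:gauge}

The following is a quantitative variant of the flattened norms of \cite{OS,I,M}. Convexity is not needed.

\begin{lemma}\label{L:gauge}
Let $0<\kappa\le1$, and let the points of $E\subset S^{d-1}$ be at mutual distance at least $\kappa$. There is a positively one-homogeneous $\psi\in C^\infty(\R^d\setminus\{0\})$ such that, with $C=C(d)$,
\[
\tfrac12|\xi|\le\psi(\xi)\le|\xi|,\qquad\tfrac12\le|D\psi(\xi)|\le C,\qquad|\xi|\|D^2\psi(\xi)\|\le C,
\]
and
\[
\dist\big(\widehat{D\psi}(\xi),E\big)\ge C^{-1}\kappa\big(|\xi|\|D^2\psi(\xi)\|\big)^{3/2}.
\]
\end{lemma}

\begin{proof}
Let $\kappa_1$ be a small dimensional multiple of $\kappa$. Fix a smooth nondecreasing $\chi:[0,\infty)\to[0,1]$ with $\chi(t)=t$ near $0$ and $\chi=1$ on $[1,\infty)$. For $e\in E$, consider the cone of points $\xi=s(e+z)$ with $s>0$, $z\in\eperp$, and $|z|\le\kappa_1$. These cones are disjoint. In each of them put
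\[
\psi(\xi)=s(1+g(z)),\qquad g(z)=\big(\sqrt{1+|z|^2}-1\big)\,\chi(|z|^2/\kappa_1^2),
\]
and elsewhere put $\psi(\xi)=|\xi|$. Then $\psi$ is smooth away from the origin and $\frac12|\xi|\le\psi\le|\xi|$. Euler's identity gives $|D\psi|\ge\frac12$.

Outside the cones, $\widehat{D\psi}=\hat\xi$ is at distance at least $\kappa_1/2$ from $E$, and the claims are clear. Inside the cone at $e$,
\[
D\psi=(1+g-\langle z,Dg\rangle)e+Dg,\qquad|\xi|\|D^2\psi\|\le C\|D^2g\|\le C|z|^2/\kappa_1^2.
\]
Both factors of $g$ are radial and nondecreasing, so $|z|^3/(C\kappa_1^2)\le|Dg|\le C|z|$. If $\kappa_1/\kappa$ is small, then $e$ is the point of $E$ nearest to $\widehat{D\psi}$. Therefore
\[
\dist(\widehat{D\psi},E)\ge C^{-1}|Dg|\ge C^{-1}\kappa_1(|z|/\kappa_1)^3,
\]
which gives the last inequality.
\end{proof}

\end{document}
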